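\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\ }

\title[Submonoids of hyperbolic 3-manifold groups]{Undecidability of rational constraints and submonoid membership in hyperbolic 3-manifold groups}
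\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the fundamental group of every hyperbolic $3$-manifold of finite volume, closed or cusped, has a finitely generated submonoid with undecidable membership problem. So in every closed hyperbolic $3$-manifold group, the known decidability and EDT0L theorems for equations fail for a single fixed rational constraint once the hypothesis of quasi-isometric embeddability is removed. It also follows that submonoid membership is undecidable in $\SL_2(\Z[i])$, and that it is decidable in a knot group exactly when the knot is trivial or a torus knot.

The proof simulates a counter machine on the tree dual to a pseudo-Anosov foliation, using perturbations of the fibration to multiply. For closed manifolds it relies on a second result: every closed hyperbolic $3$-manifold has virtual fibrations whose monodromies have singularities with arbitrarily many prongs.
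\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the fundamental group of a hyperbolic $3$-manifold of finite volume. In this paper we prove that a finitely generated submonoid of $G$ can simulate an arbitrary computation. Our work uses the dynamics of pseudo-Anosov maps, together with the virtual properties of $3$-manifolds due to Agol and Wise \cite{Agol08,Agol13,Wise}, to determine what happens to equations over $G$ when the variables carry unrestricted rational constraints.

A rational constraint requires a variable to take its value in a set described by a finite automaton. In free groups, equations with arbitrary rational constraints are decidable by Diekert, Guti\'errez and Hagenah \cite{DGH}, and their solution sets are EDT0L languages by Ciobanu, Diekert and Elder \cite{CDE}. For hyperbolic groups, decidability is due to Rips and Sela \cite{RS} and to Dahmani and Guirardel \cite{DG}, and the EDT0L description to Ciobanu and Elder \cite{CE}. The theorems of \cite{DG,CE} allow only those constraints which are \emph{quasi-isometrically embeddable}. Some restriction is needed in general, since Rips \cite{Rips} built hyperbolic groups with undecidable subgroup membership problem. Those groups are manufactured from an undecidable problem, however, and say nothing about the hyperbolic groups that come from geometry.

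The simplest constrained system is $X=g$, $X\in R$. Solving it is the \emph{rational subset membership problem}, which includes membership in finitely generated submonoids and subgroups; see Lohrey's survey \cite{Lohrey}. It is decidable in free groups by Benois \cite{Benois}, and positive results for families of submonoids of surface groups appear in \cite{FG,ABDFR}. For $3$-manifold groups the word and conjugacy problems are decidable \cite{AFWd}, and so is subgroup membership, by Friedl and Wilton \cite{FW}.

The closest negative result is due to Lohrey and Steinberg \cite{LS}: submonoid membership is undecidable in the right-angled Artin group $A(P_4)$ of a path with four vertices. By Niblo and Wise \cite{NW}, this group embeds in the group of every non-geometric graph manifold. It contains $\Z\times F_2$, so it embeds in no hyperbolic $3$-manifold group. Ciobanu and Garreta \cite{CG} obtain undecidability for systems of equations in hyperbolic groups with constraints in the abelianisation, but there each constraint is a decidable set. To our knowledge the submonoid membership problem had not been settled for any hyperbolic $3$-manifold of finite volume. We settle it for all of them.

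\begin{theoremx}[Submonoids]\label{thm:main}
Let $\Gamma$ be a lattice in $\Isom(\HH^3)$, and let $E\subseteq\N$ be recursively enumerable. Then there are a finitely generated submonoid $N\subseteq\Gamma$ and elements $s,c,s'\in\Gamma$ such that, for all $m\in\N$,
\[ s\,c^{2^m}s'\in N\quad\Longleftrightarrow\quad m\in E.\]
In particular, $\Gamma$ has a fixed finitely generated submonoid with undecidable membership problem.
\end{theoremx}

Theorem~\ref{thm:main} follows from a criterion for groups acting on trees (Theorem~\ref{thm:criterion}), and has the following consequences.

\begin{corollary}[Equations]\label{cor:equations}
Let $G$ be the fundamental group of a closed hyperbolic $3$-manifold, with any finite symmetric generating set. There is a fixed rational set $R\subseteq G$ such that
\begin{enumerate}
\item no algorithm decides, on input $g\in G$, whether the system $X=g$, $X\in R$ has a solution;
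\item the solutions of $X=X$, $X\in R$, written as shortlex geodesics, form a language which is not recursive, and so is neither EDT0L nor context-sensitive.
\end{enumerate}
\end{corollary}

Submonoid membership is decidable in $\SL_2(\Z)$, by Choffrut and Karhum\"aki \cite{CK}. Adjoining the square root of any negative integer changes this.

\begin{corollary}[Matrices]\label{cor:matrices}
For every integer $d\geq1$, the group $\SL_2(\Z[\sqrt{-d}])$ has a finitely generated submonoid with undecidable membership problem.
\end{corollary}

\begin{corollary}[$3$-manifolds and knots]\label{cor:knots}
Let $M$ be a compact, connected, orientable, irreducible $3$-manifold whose boundary is empty or a union of tori.
\begin{enumerate}
\item If $M$ is neither Seifert fibred nor a Sol manifold, then $\pi_1M$ has a finitely generated submonoid with undecidable membership problem.
\item If $\partial M\neq\emptyset$, then each of the submonoid and rational subset membership problems is decidable in $\pi_1M$ if and only if $M$ is Seifert fibred.
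\end{enumerate}
In particular, these problems are decidable in the group of a knot if and only if the knot is trivial or a torus knot.
\end{corollary}

Our simulation needs a fibration whose monodromy has a puncture, or a singularity with at least five prongs. For closed manifolds this is supplied by the next result.

\begin{theoremx}[Many prongs]\label{thm:prongs}
Let $M$ be a closed hyperbolic $3$-manifold and $k\geq3$. Then some finite cover of $M$ is the mapping torus of a pseudo-Anosov homeomorphism whose invariant foliations have a singularity with at least $k$ prongs.
\end{theoremx}

Here is the idea of the simulation. A fibred group acts on the tree dual to an invariant foliation of the monodromy. We build two automata which travel through this tree without backtracking, and which from time to time make a sharp turn at a branch point. If they join the same two points, they turn sharply at the same places. At each such place the two group elements computed so far differ by a power $c^n$ of a periodic orbit, and the integer $n$ is our register. Between sharp turns both automata follow level sets of a homomorphism $\varphi$ close to the fibration. Passing from an orbit $c_1$ to an orbit $c_2$ therefore multiplies $n$ by $\varphi(c_1)/\varphi(c_2)$, and varying $\varphi$ gives enough multipliers to run a counter machine.

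Several ingredients have older sources. Checking a computation by comparing two rational sets goes back to Aalbersberg and Hoogeboom \cite{AH}. Recording the states of an automaton in the generators of a monoid is a device of Lohrey and Steinberg \cite{LS}. Proposition~\ref{prop:level} is an automata-theoretic form of the stability of fibrations under perturbation (compare Fried \cite{Fried}). The study of a transverse surface through its projection along a flow is due to Cooper, Long and Reid \cite{CLR} and Fenley \cite{Fenley}.

Sections~\ref{sec:automata} and~\ref{sec:geometry} contain the background on automata, trees and $3$-manifolds. In Section~\ref{sec:tiled} we simulate a machine by a rational set, and in Section~\ref{sec:monoid} we replace that set by a submonoid. Section~\ref{sec:cusped} applies this to fibred manifolds and completes the cusped case. Section~\ref{sec:closed} proves Theorem~\ref{thm:prongs} and completes the closed case. The corollaries are proved in Section~\ref{sec:further}.

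\section{Preliminaries -- rational sets and machines}\label{sec:automata}

An \emph{automaton} over a group $G$ is a finite directed graph with an initial state, a final state, and edges labelled by elements of $G$. The label of a path is the product of the labels of its edges, and a path from the initial state to the final state is \emph{accepting}. A subset of $G$ is \emph{rational} if it is the set of labels of the accepting paths of some automaton. Finitely generated submonoids are rational.

Our geometric construction can multiply only by numbers close to $1$, so we use the following model of computation.

\begin{definition}[Machines]\label{def:machine}
Let $b_0\geq1$. A \emph{$b_0$-machine} is a finite directed graph with a start vertex having no incoming edges, a different halt vertex having no outgoing edges, and edges numbered $1,\dots,K$. Edge $k$ carries a map
\[ n\longmapsto \frac{b_k'}{b_k}\,n+e_k,\qquad b_k,b_k',e_k\in\Z,\quad b_k,b_k'\geq b_0,\quad |b_k-b_k'|\leq1 .\]
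The machine \emph{accepts} $n\in\Z$ if, along some path from start to halt, these maps take $n$ to $0$ and all the intermediate values are integers.
\end{definition}

\begin{lemma}\label{lem:machine}
Let $E\subseteq\N$ be recursively enumerable and $b_0\geq1$. There are an integer $D\geq1$ and a $b_0$-machine which accepts $D2^m$ if and only if $m\in E$.
\end{lemma}

\begin{proof}
By Minsky \cite{Minsky} there is a counter machine which, started with $m$ in its first counter and $0$ in the others, halts if and only if $m\in E$. We may assume that it empties its counters before halting. Following Minsky, assign distinct primes to the counters, with $2$ for the first, and store the counters as the exponents of these primes in an integer $x$. Choose $D\geq b_0$ coprime to all these primes, and represent $x$ by $n=Dx$.

A single edge with $b=b'=D$ adds any constant to $x$. To multiply $x$ by one of the primes $p$, use a chain of edges with multipliers $(j+1)/j$ for $j=D,\dots,pD-1$. The values $(j+1)x$ along the chain are integers. To divide by $p$, use the inverse chain, with values $jx/p$ for $j=pD,\dots,D$. These are all integers if $p\mid x$, and the last is not an integer if $p\nmid x$.

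To test that $p\nmid x$, provide one branch for each $0<j<p$, which subtracts $j$, divides by $p$, multiplies by $p$ and adds $j$. We have now implemented increments, decrements and zero tests. Begin with an edge carrying the identity map, and finish by subtracting $1$ from $x$.
\end{proof}

\section{Preliminaries -- trees and 3-manifolds}\label{sec:geometry}

\subsection{Trees}
Let $T$ be an $\R$-tree. We write $[x,y]$ for the oriented arc from $x$ to $y$, which is \emph{degenerate} if $x=y$. A \emph{direction} at $x$ is a component of $T\setminus\{x\}$, and a \emph{turn} at $x$ is a set of two distinct directions at $x$. An arc takes a turn at each of its interior points. For $x\neq y$, the \emph{initial direction} of $[x,y]$ is the direction at $x$ containing $y$, and its \emph{terminal direction} is the direction at $y$ containing $x$.

We use two standard facts without comment. Connected subsets of $T$ are convex. A concatenation of non-degenerate arcs is an arc, provided that the terminal direction of each differs from the initial direction of the next.

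\subsection{Pseudo-Anosov maps}\label{sec:pA}
References for this subsection are \cite{FLP} and \cite[Chapter 11]{Kapovich}. Let $\Sigma$ be a closed orientable surface, $Z\subset\Sigma$ a finite and possibly empty set of punctures, and $f$ an orientation-preserving pseudo-Anosov homeomorphism of $\Sigma\setminus Z$. There is a singular flat metric in which $f$ stretches the leaves of the \emph{horizontal} foliation by a factor $\lambda>1$, and shrinks those of the \emph{vertical} foliation by the same factor. We call the singularities and the punctures \emph{special points}. In either foliation, no leaf segment has special points at both ends, and every half-leaf that does not end at a special point is dense.

Let $X$ be the metric completion of the universal cover of $\Sigma\setminus Z$. A special point of $X$ has $p\geq3$ vertical prongs, where $p=\infty$ over a puncture. They cut $X$ into $p$ \emph{sectors}, arranged like $\Z/p\Z$ (like $\Z$ if $p=\infty$), and each sector contains one horizontal prong. We regard a special point together with all its vertical prongs as a single leaf.

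Collapsing each vertical leaf to a point gives an $\R$-tree $T$, the \emph{dual tree}, metrised by the transverse measure. Horizontal segments embed in $T$. The directions at a point of $T$ correspond to the components of the complement of the leaf: two for a regular leaf, and the sectors otherwise.

The fundamental group $G$ of the mapping torus of $f$ is the group of all lifts to $X$ of powers of $f$. Define $\varphi_0\colon G\to\Z$ by $\varphi_0(g)=j$ if $g$ is a lift of $f^j$. Then $\ker\varphi_0=\pi_1(\Sigma\setminus Z)$, and $g$ acts on $T$ multiplying distances by $\lambda^{\varphi_0(g)}$. If $Z=\emptyset$, then $\ker\varphi_0$ acts freely on $T$. Every finite index subgroup of $G$ arises in the same way from a pseudo-Anosov map of a finite cover of $\Sigma\setminus Z$, with the same $X$ and $T$.

\subsection{Virtual properties}
The following results are collected, with full attributions, in \cite{AFW}.

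\begin{theorem}\label{thm:virtual}
Let $M$ be an orientable hyperbolic $3$-manifold of finite volume.
\begin{enumerate}
\item \textup{(Agol \cite{Agol08,Agol13}, Wise \cite{Wise}, Thurston.)} Some finite cover of $M$ is the mapping torus of a pseudo-Anosov map.
\item \textup{(\cite{Agol13,Wise,HW,CDW}.)} Every geometrically finite subgroup of $\pi_1M$ is separable, and is a retract of a finite index subgroup.
\item \textup{(Tameness and the covering theorem.)} A finitely generated subgroup of $\pi_1M$ which is not geometrically finite contains, with finite index, the fibre group of a fibration of a finite cover.
\item \textup{(Agol \cite[Theorem 5.1]{Agol08} and \cite{Agol13}, Fried \cite{Fried}.)} If $M$ is closed and $0\neq\eta\in H^1(M;\Z)$, then in some finite cover the pull-back of $\eta$ lies in the closed cone over a fibred face. That cover is therefore a pseudo-Anosov mapping torus, in such a way that $\eta$ is non-negative on every closed orbit of the suspension flow.
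\end{enumerate}
\end{theorem}

\section{Computing with rational sets}\label{sec:tiled}

\subsection{Tiled trees}
Let a finitely generated group $G$ act by homeomorphisms on an $\R$-tree $T$. Suppose that the turns of $T$ are divided, $G$-invariantly, into \emph{smooth} and \emph{sharp} ones. An arc is \emph{smooth} if all the turns it takes are smooth.

\begin{definition}[Tiled tree]\label{def:tiled}
We call $T$ a \emph{tiled tree} for $G$ if there are points $a_1,a_2\in T$, directions $\alpha_i$ at $a_i$, elements $c_1,c_2\in G$, a homomorphism $\varphi_0\colon G\to\Z$, and a finite set $\cP$ of non-degenerate smooth arcs with endpoints in $Ga_1\cup Ga_2$, with the following properties. The arcs $g\tau$ with $g\in G$ and $\tau\in\cP$ are called \emph{tiles}.
\begin{enumerate}
\item[(T1)] Each direction at $a_i$ has stabiliser $\langle c_i\rangle$, and belongs to only finitely many smooth turns.
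\item[(T2)] We have $\varphi_0(c_1)=\varphi_0(c_2)=1$, and $c_1,c_2$ are linearly independent in $H_1(G;\Q)$.
\item[(T3)] Each $\tau\in\cP$ is a finite concatenation of tiles $g\tau'$ with $\tau'\in\cP$ and $\varphi_0(g)<0$.
\item[(T4)] For all $i,j\in\{1,2\}$ there are $h_{ij}\in G$ and a sharp turn $\{\beta_{ij},\alpha_j\}$ at $a_j$ such that $[a_i,h_{ij}a_j]$ is a non-degenerate smooth arc, is a finite concatenation of tiles, and has initial direction $\alpha_i$ and terminal direction $h_{ij}\beta_{ij}$.
\end{enumerate}
\end{definition}

This section and the next prove the following criterion.

\begin{theorem}\label{thm:criterion}
Suppose that $G$ has a tiled tree, and let $E\subseteq\N$ be recursively enumerable. Then there are a finitely generated submonoid $N\subseteq G$ and $s,c,s'\in G$ such that $sc^{2^m}s'\in N$ if and only if $m\in E$.
\end{theorem}

Fix a tiled tree. By (T1) and (T2) the orbits $Ga_1$ and $Ga_2$ are distinct. A \emph{corner of type $i$} of an arc is an interior point which lies in $Ga_i$ and at which the arc takes a sharp turn. The \emph{corner word} of the arc is the sequence of types of its corners, and is invariant under $G$. Every arc we consider is a finite concatenation of smooth arcs, so its corner word is a finite word over $\{1,2\}$.

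Call $g\in G$ an \emph{$(i,j)$-step} if $[a_i,ga_j]$ is non-degenerate and smooth, with initial direction $\alpha_i$ and terminal direction $g\beta_{ij}$. Thus $h_{ij}$ is an $(i,j)$-step. By (T1), if $g$ is an $(i,j)$-step then so is every element of $\langle c_i\rangle g\langle c_j\rangle$.

\begin{lemma}\label{lem:steps}
Let $g_l$ be an $(i_{l-1},i_l)$-step for $1\leq l\leq t$, and put $u_l=g_1\cdots g_l$ and $u_0=1$. Then $[a_{i_0},u_ta_{i_t}]$ is the concatenation of the arcs $[u_{l-1}a_{i_{l-1}},u_la_{i_l}]$. Its corners are the points $u_la_{i_l}$ with $0<l<t$, and it leaves the $l$th corner in the direction $u_l\alpha_{i_l}$.
\end{lemma}

\begin{proof}
Each piece is smooth. The terminal direction of the $l$th piece and the initial direction of the next form the sharp turn $u_l\{\beta_{i_{l-1}i_l},\alpha_{i_l}\}$. In particular they are distinct.
\end{proof}

\subsection{Following a level set}
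Fix one subdivision as in (T3) for each $\tau\in\cP$, and let $\Delta$ be the finite set of elements $g$ which occur in these subdivisions. A homomorphism $\varphi\colon G\to\Q$ is \emph{admissible} if it is positive on $c_1$ and $c_2$ and negative on $\Delta$. For example, $\varphi_0$ is admissible.

\begin{lemma}\label{lem:admissible}
There is $b_0\geq1$ such that, for all integers $b,b'\geq b_0$ with $|b-b'|\leq1$, some admissible $\varphi$ has $\varphi(c_1)=b'$ and $\varphi(c_2)=b$.
\end{lemma}

\begin{proof}
By (T2) there is $\psi\colon G\to\Q$ with $\psi(c_1)=1$ and $\psi(c_2)=0$. Choose an integer $b_0>\max_{g\in\Delta}|\psi(g)|$, and put $\varphi=b\varphi_0+(b'-b)\psi$.
\end{proof}

An automaton is \emph{based} if each state $q$ is given a point $z_q\in Ga_1\cup Ga_2$. Consider a path through states $q_0,\dots,q_t$ with labels $g_1,\dots,g_t$, and put $x_l=g_1\cdots g_lz_{q_l}$. Its \emph{track} is the path in $T$ obtained by concatenating the arcs $[x_{l-1},x_l]$.

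The next proposition is the key technical result of this section.

\begin{proposition}\label{prop:level}
Let $i,j\in\{1,2\}$ and let $\varphi$ be admissible. There is a based automaton $\cA_{ij}(\varphi)$, accepting a set $L_{ij}(\varphi)$, with the following properties.
\begin{enumerate}
\item The initial state is based at $a_i$ and has no incoming edges. The final state is based at $a_j$ and has no outgoing edges. No edge joins these two states, and only edges into the final state have degenerate track.
\item If an accepting path has label $g$, then $g$ is an $(i,j)$-step, the track is $[a_i,ga_j]$, and $\varphi(g)=\varphi(h_{ij})$.
\item If $n,n'\in\Z$ satisfy $n\varphi(c_i)=n'\varphi(c_j)$, then $g^{-1}c_i^ng'=c_j^{n'}$ for some $g,g'\in L_{ij}(\varphi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $h=h_{ij}$. We regard a tile as coming with an expression $g\tau$, and call $\varphi(g)$ its \emph{height}. Put $w=\max_{g\in\Delta}|\varphi(g)|$. Subdividing a tile by (T3) lowers heights by at most $w$, and by at least a fixed positive amount. So, by repeatedly subdividing the pieces of height greater than $w$, we can write any tile of non-negative height as a finite concatenation of tiles with heights in $[0,w]$.

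Since $G$ is finitely generated, $\varphi(G)\cap[0,w]$ is finite. Hence there is a finite set $\cW$ of tiles such that every tile with height in $[0,w]$ has the form $gW$ with $g\in\ker\varphi$ and $W\in\cW$.

The states of $\cA_{ij}(\varphi)$ are the initial state, the final state, and the tiles $W\in\cW$, each based at its terminal point. There is an edge labelled $g$
\begin{itemize}
\item from the initial state to $W$, if $\varphi(g)=0$ and $gW$ has initial direction $\alpha_i$;
\item from $W$ to $W'$, if $\varphi(g)=0$ and the terminal direction of $W$ forms a smooth turn with the initial direction of $gW'$;
\item from $W$ to the final state, if $\varphi(g)=\varphi(h)$ and $W$ has terminal direction $g\beta_{ij}$.
\end{itemize}
In each case $\varphi(g)$ is prescribed, and $g$ sends a given direction to one of finitely many directions. By (T1) and admissibility, $\varphi$ is injective on the stabiliser of each direction involved. So there are finitely many edges.

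Item (1) is clear. The track of an accepting path is a non-empty concatenation of tiles meeting in smooth turns. It is therefore a smooth arc, and (2) follows.

For (3), let $m,m'\in\Z$ satisfy $m\varphi(c_i)=m'\varphi(c_j)$, and put $g_m=c_i^mhc_j^{-m'}$. This is an $(i,j)$-step with $\varphi(g_m)=\varphi(h)$, and
\[ [a_i,g_ma_j]=c_i^m[a_i,ha_j]. \]
If $m$ is large, then by (T4) this smooth arc is a concatenation of tiles of non-negative height. It is therefore a concatenation of tiles $y_1W_1,\dots,y_tW_t$ with $y_l\in\ker\varphi$ and $W_l\in\cW$. The elements
\[ y_1,\quad y_1^{-1}y_2,\quad\dots,\quad y_{t-1}^{-1}y_t,\quad y_t^{-1}g_m \]
label the edges of an accepting path through $W_1,\dots,W_t$. So $g_m\in L_{ij}(\varphi)$ for all such pairs $(m,m')$ with $m$ large. Pairs with $m$ arbitrarily large exist, and if $(m,m')$ is a pair then so is $(m+n,m'+n')$. Take $g'=g_m$ and $g=g_{m+n}$.
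\end{proof}

\subsection{The simulation}\label{sec:simulation}
Take $b_0$ from Lemma~\ref{lem:admissible}, and fix a $b_0$-machine with edges $1,\dots,K$. For each edge $k$ choose an admissible $\varphi_k$ with $\varphi_k(c_1)=b_k'$ and $\varphi_k(c_2)=b_k$, and put
\[ U_k=L_{11}(\varphi_0)^k\;L_{12}(\varphi_k)\;L_{21}(\varphi_0),\qquad V_k=U_k\,c_1^{e_k}. \]
The first $k$ factors serve only to write the number of the edge into the corner word.

Let $\cA_U$ be the based automaton obtained from the machine by replacing each edge $k$ with the corresponding $k+2$ automata of Proposition~\ref{prop:level}, joined end to end. Define $\cA_V$ in the same way, but multiply on the right by $c_1^{e_k}$ the labels of the edges into the final state of the last of these $k+2$ automata. The accepted sets are
\[ U=\bigcup U_{k_1}\cdots U_{k_r},\qquad V=\bigcup V_{k_1}\cdots V_{k_r}, \]
where the unions are over all paths $k_1,\dots,k_r$ from start to halt.

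By Lemma~\ref{lem:steps}, the track of an accepting path in either automaton is an arc, with corner word
\begin{equation}\label{eq:word}
1^{k_1}\,2\;1^{k_2+1}\,2\;\cdots\;1^{k_r+1}\,2 .
\end{equation}

\begin{proposition}\label{prop:simulation}
For $n\in\Z$, we have $c_1^n\in UV^{-1}$ if and only if the machine accepts $n$.
\end{proposition}

\begin{proof}
Suppose $u=c_1^nv$ with $u\in U$ and $v\in V$. Then $[a_1,ua_1]=c_1^n[a_1,va_1]$, so these arcs have the same corner word. By \eqref{eq:word}, $u$ and $v$ come from the same path in the machine. Thus $u=g_1\cdots g_t$ and $v=g_1'\cdots g_t'$, where $g_l$ and $g_l'$ are $(i_{l-1},i_l)$-steps. They lie in the same set $L_{i_{l-1}i_l}(\varphi)$, except that at the end of an edge $k$ the element $g'_l$ has the extra factor $c_1^{e_k}$.

Put $u_l=g_1\cdots g_l$ and $v_l=g'_1\cdots g_l'$. For $0<l<t$, comparing the directions in which the two arcs leave their $l$th corners gives $u_l\alpha_{i_l}=c_1^nv_l\alpha_{i_l}$. By (T1) there are \emph{integers} $n_l$ with
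\[ u_l^{-1}c_1^nv_l=c_{i_l}^{n_l}. \]
This also holds for $l=0$ and $l=t$, with $n_0=n$ and $n_t=0$. Consequently
\begin{equation}\label{eq:onestep}
g_l^{-1}\,c_{i_{l-1}}^{n_{l-1}}\,g_l'=c_{i_l}^{n_l}\qquad(1\leq l\leq t).
\end{equation}

Apply to \eqref{eq:onestep} the homomorphism $\varphi$ belonging to the $l$th step, and use Proposition~\ref{prop:level}(2). Within an edge $k$, each $(1,1)$-step gives $n_l=n_{l-1}$, the $(1,2)$-step gives $n_l=(b_k'/b_k)n_{l-1}$, and the $(2,1)$-step gives $n_l=n_{l-1}+e_k$. So the machine accepts $n$.

Conversely, suppose the machine accepts $n$. The same three rules define integers $n=n_0,n_1,\dots,n_t=0$. Proposition~\ref{prop:level}(3) supplies $g_l$ and $g_l'$ satisfying \eqref{eq:onestep}, once we append $c_1^{e_k}$ to $g_l'$ at the end of each edge $k$. Their products $u\in U$ and $v\in V$ satisfy $u^{-1}c_1^nv=1$.
\end{proof}

\section{From rational sets to submonoids}\label{sec:monoid}

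A product of monoid generators need not respect the states of an automaton. We enforce the states by attaching to each of them an arc with a recognisable corner word.

\begin{proposition}\label{prop:monoid}
Let $U$ and $V$ be as in \S\ref{sec:simulation}. There are a finitely generated submonoid $N\subseteq G$ and $s,s'\in G$ such that, for all $n\in\Z$, we have $sc_1^ns'\in N$ if and only if $c_1^n\in UV^{-1}$.
\end{proposition}

\begin{proof}
\step{Step 1: The automaton.}
Reverse the edges of $\cA_V$, invert their labels, and identify its halt vertex with that of $\cA_U$. Delete all edges which lie on no accepting path. This gives a based automaton $\cA$ accepting $UV^{-1}$. Its initial state $\iota$ has no incoming edges, its final state $\omega\neq\iota$ has no outgoing edges, and $z_\iota=z_\omega=a_1$.

Call an arc \emph{plain} if its corner word has no factor $1^{K+2}$. By \eqref{eq:word}, the track of any path in $\cA$ is a concatenation of two plain arcs, possibly degenerate. A non-empty closed path lies in one of the two halves of $\cA$, so its track is a single arc. By Proposition~\ref{prop:level}(1), no two consecutive edges of one half both have degenerate track, so this arc is non-degenerate.

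\step{Step 2: The generators.}
For each state $q$ and each $r\in\{1,\dots,5\}$ choose an integer $k(q,r)\geq K+2$, all these integers being distinct. Put $w_{q,r}=2\,1^{k(q,r)}\,2$, which is a palindrome. By Lemma~\ref{lem:steps}, applied to products of the elements $h_{ij}$, every word over $\{1,2\}$ is the corner word of an arc from $z_q$ to a point of $Ga_1$. So we can choose $s_q\in G$ such that
\[ \Lambda_q=[z_q,s_qa_1]\quad\text{has corner word}\quad w_{q,1}w_{q,2}\cdots w_{q,5}. \]

An arc with corner word $w_{q,r}$ will be called a \emph{$(q,r)$-stamp}. Cut $\Lambda_q$, at points which are not corners, into five consecutive stamps $\sigma_{q,1},\dots,\sigma_{q,5}$. Observe that a plain arc contains no stamp. Moreover, $w_{p,r}$ occurs in the corner word of $\Lambda_q$ only if $p=q$, and then exactly once.

Let $N$ be generated by the elements $s_p^{-1}gs_q$, one for each edge from $p$ to $q$ labelled $g$. Put $s=s_\iota^{-1}$ and $s'=s_\omega$. Multiplying the generators along an accepting path shows that $c_1^n\in UV^{-1}$ implies $sc_1^ns'\in N$. The remaining steps prove the converse.

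\step{Step 3: A single path.}
Let $g$ label a non-empty path from $p$ to $q$, and put $y=s_p^{-1}gs_q$. We claim that $[a_1,ya_1]$ begins with a $(p,5)$-stamp followed by a $(p,4)$-stamp, that it ends with a $(q,4)$-stamp followed by a $(q,5)$-stamp, and that these four stamps have disjoint interiors.

First we check that no $\sigma_{p,r}$ lies in $g\Lambda_q$. This is clear if $p\neq q$. Suppose $p=q$ and $g^{-1}\sigma_{p,r}\subseteq\Lambda_p$. Since $w_{p,r}$ occurs only once, $g$ permutes the corners of $\sigma_{p,r}$, preserving or reversing their order. So $g^2$ fixes all of them. It then fixes a direction at a point of $Ga_1$ and a direction at a point of $Ga_2$. By (T1), $g^2$ is conjugate both to a power of $c_1$ and to a power of $c_2$, so $g^2=1$ by (T2). But $g^2$ labels a non-empty closed path, whose track $[z_p,g^2z_p]$ is non-degenerate by Step~1. This is a contradiction. In the same way, no $g\sigma_{q,r}$ lies in $\Lambda_p$.

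Let $T'$ be the union of the track of the path with $g\Lambda_q$. This is a compact subtree containing $z_p$, so $\Lambda_p\cap T'$ is an initial subarc of $\Lambda_p$. We can cut this subarc at two points into pieces each of which lies in a plain arc or in $g\Lambda_q$. No piece contains any $\sigma_{p,r}$. Hence $\Lambda_p\cap T'$ contains at most two of the $\sigma_{p,r}$, and so $\sigma_{p,4}\cup\sigma_{p,5}$ is disjoint from $T'$.

Since $gs_qa_1\in T'$, the arc $[s_pa_1,gs_qa_1]$ begins by traversing $\sigma_{p,5}$ and $\sigma_{p,4}$ backwards. By symmetry it ends with $g\sigma_{q,4}$ and $g\sigma_{q,5}$, which lie in $T'$. Translating by $s_p^{-1}$ proves the claim.

\step{Step 4: An arbitrary product.}
Grouping generators along maximal paths, we can write any non-empty product of generators as
\[ y_1\cdots y_m,\qquad y_l=s_{p_l}^{-1}g_ls_{q_l}, \]
where $g_l$ labels a non-empty path from $p_l$ to $q_l$, and $q_l\neq p_{l+1}$. Put $I_l=y_1\cdots y_{l-1}[a_1,y_la_1]$. The overlap $I_l\cap I_{l+1}$ is a terminal subarc of $I_l$ and an initial subarc of $I_{l+1}$.

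Consider the stamp ending $I_l$ and the stamp beginning $I_{l+1}$. If the overlap contained either of them, then one would contain the other. This is impossible, since $k(q_l,5)\neq k(p_{l+1},5)$. So after deleting the overlaps we are left with non-degenerate arcs which meet without backtracking. It follows that $[a_1,y_1\cdots y_ma_1]$ contains $2m$ stamps with disjoint interiors, of kinds $(p_1,4),(q_1,4),\dots,(p_m,4),(q_m,4)$.

\step{Step 5: Comparison with the target.}
Suppose $x=s_\iota^{-1}c_1^ns_\omega\in N$. We have $x\neq1$, since otherwise $\Lambda_\iota=c_1^n\Lambda_\omega$. So $x=y_1\cdots y_m$ as in Step~4, with $m\geq1$.

The arcs $\Lambda_\iota$ and $c_1^n\Lambda_\omega$ both start at $a_1$. Hence $[a_1,xa_1]$ can be cut at one point into two pieces, lying in translates of $\Lambda_\iota$ and $\Lambda_\omega$. Each piece contains at most one of the $2m$ stamps from Step~4, and at most one of those stamps has the cut point in its interior. So $2m\leq3$, and $m=1$.

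At least three of the four stamps from Step~3 now lie within one or other of the two pieces. This forces $p_1,q_1\in\{\iota,\omega\}$. The path from $p_1$ to $q_1$ is non-empty, so $p_1=\iota$ and $q_1=\omega$. Therefore $c_1^n=g_1\in UV^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Take $b_0$ from Lemma~\ref{lem:admissible}, and the integer $D$ and the machine from Lemma~\ref{lem:machine}. Apply Propositions~\ref{prop:simulation} and~\ref{prop:monoid}, and put $c=c_1^D$.
\end{proof}

\section{Submonoids in fibred and cusped manifolds}\label{sec:cusped}

In this section we construct tiled trees. We keep the notation of \S\ref{sec:pA}.

\begin{proposition}\label{prop:fibred}
Let $G$ be the fundamental group of a pseudo-Anosov mapping torus. Suppose that $X$ has a special point with at least five vertical prongs, possibly infinitely many. Then some finite index subgroup of $G$ has a tiled tree.
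\end{proposition}

\begin{proof}
We use the dual tree $T$. Every turn at a regular leaf is declared smooth. A turn at the leaf of a special point is declared smooth if its two sectors are adjacent, and sharp otherwise. A horizontal segment with no special point in its interior crosses vertical leaves only at regular points, so its image in $T$ is a smooth arc.

\step{Step 1: Stabilisers.}
Replacing $f$ by a power, and so $G$ by a finite index subgroup, we may assume that $f$ fixes every special point of $\Sigma$ and every prong. For each special point $x\in X$ there is then a lift $c_x$ of $f$ which fixes $x$ and one of its prongs. As $c_x$ preserves orientation, it fixes all prongs and sectors at $x$.

If $g\in G$ preserves a sector at $x$, then $gc_x^{-\varphi_0(g)}$ is a deck transformation preserving that sector, and so is trivial. Thus every direction at the image of $x$ in $T$ has stabiliser $\langle c_x\rangle$. Each such direction lies in two smooth turns.

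\step{Step 2: Independence in homology.}
Let $x_1$ be a special point with at least five prongs. The mapping torus is hyperbolic, by Thurston's theorem. Choose $x_2\in Gx_1$ such that $c_{x_1}$ and its conjugate $c_{x_2}$ have no common fixed point in $\partial\HH^3$. By ping-pong, suitable powers of these two elements freely generate a geometrically finite subgroup. By Theorem~\ref{thm:virtual}(2), a finite index subgroup $G'\leq G$ retracts onto it. So these powers are linearly independent in $H_1(G';\Q)$.

Replace $G$ by $G'$ and repeat Step~1. The space $X$ does not change. The new elements $c_{x_1}$ and $c_{x_2}$ preserve the sectors at $x_1$ and $x_2$, so they are non-zero powers of the old ones. They are therefore independent in $H_1(G';\Q)$, and hence in the rational homology of the new group $G\leq G'$. Put $c_i=c_{x_i}$, and let $a_i$ be the image of $x_i$ in $T$. Then (T1) and (T2) hold.

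\step{Step 3: Tiles.}
Let $\widetilde J_i$ be a short closed initial segment of a vertical prong at $x_i$. Let $J_i$ be its image in $\Sigma$, and put $J=J_1\cup J_2$. Every lift of $J_i$ collapses to a point of $Ga_i$. Since $f$ fixes prongs and shrinks vertical leaves, $f(J)\subseteq J$.

A \emph{return segment} is a non-degenerate oriented horizontal segment in $\Sigma$ with endpoints on $J$, whose interior avoids $J$ and the special points. We recall the usual description of the first return map to $J$. Only finitely many points of $J$ have a horizontal half-leaf which reaches a special point or an endpoint of $J$ no later than its first return to $J$. Over each complementary open interval, the return segments leaving on a given side sweep out a rectangle.

So, with finitely many exceptions, the return segments fall into finitely many parallel families. The segments in a lift of one family all have the same image in $T$. The images of lifts of return segments therefore form finitely many orbits under $\ker\varphi_0$. Let $\cP$ be a set of representatives. These are non-degenerate smooth arcs with endpoints in $Ga_1\cup Ga_2$.

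Since $f(J)\subseteq J$, the image under $f$ of a return segment is a finite concatenation of return segments. So for $\tau\in\cP$, the arc $c_1\tau$ is a concatenation of tiles $g\tau'$ with $\varphi_0(g)=0$. Hence $\tau$ is the concatenation of the tiles $c_1^{-1}g\tau'$, and (T3) holds.

\step{Step 4: Connecting arcs.}
There are at least five sectors at $x_i$. So we can choose a sector $\alpha_i$ which is neither equal nor adjacent to either of the two sectors bordering $\widetilde J_i$.

Given $i$ and $j$, follow the horizontal prong from $x_i$ in the sector $\alpha_i$. It meets no further special point, and its image in $\Sigma$ is dense, so it crosses the interior of $h_{ij}\widetilde J_j$ for some $h_{ij}\in\ker\varphi_0$. The segment up to this crossing is a concatenation of lifts of return segments. It maps to the smooth arc $[a_i,h_{ij}a_j]$, which has initial direction $\alpha_i$. The terminal direction is $h_{ij}\beta_{ij}$, where $\beta_{ij}$ is a sector bordering $\widetilde J_j$. By the choice of $\alpha_j$, the turn $\{\beta_{ij},\alpha_j\}$ is sharp. This proves (T4).
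\end{proof}

We can now prove the main result for lattices with cusps.

\begin{theorem}[Cusped]\label{thm:cusped}
Theorem~\ref{thm:main} holds when $\Gamma$ is not cocompact.
\end{theorem}

\begin{proof}
By Selberg's lemma and Theorem~\ref{thm:virtual}(1), some finite index subgroup of $\Gamma$ is the group of a pseudo-Anosov mapping torus. The fibre has a puncture, so $X$ has a point with infinitely many prongs. By Proposition~\ref{prop:fibred} and Theorem~\ref{thm:criterion}, the required $N,s,c,s'$ exist in a subgroup of $\Gamma$.
\end{proof}

\section{Submonoids in closed manifolds}\label{sec:closed}

At a singularity with three prongs any two sectors are adjacent. So the dual tree of a closed fibred manifold may have no sharp turns at all, and passing to a finite cover does not change the tree. We need a different virtual fibration. We find one whose flow is almost transverse to a surface with $k$ sheets facing away from a common axis, and show that each sheet requires its own prong.

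We use two further results. The first builds on the surface subgroup construction of Kahn and Markovic \cite{KM}.

\begin{theorem}[Sun \cite{Sun}]\label{thm:sun}
Let $M$ be a closed orientable hyperbolic $3$-manifold and $n\geq2$. There is a compact connected orientable surface $P$, with $\chi(P)<0$ and $\partial P\neq\emptyset$, with the following property. The $2$-complex $X_n$ obtained from $P$ by dividing each boundary circle by a rotation of order $n$ admits a $\pi_1$-injective map to $M$.
\end{theorem}

A closed oriented surface embedded in a $3$-manifold is \emph{taut} if it realises the Thurston norm of its homology class, and no non-empty union of its components is null-homologous. The next result is a strong form of Mosher's transverse surface theorem \cite{Mosher}.

\begin{theorem}[Landry, Minsky and Taylor \cite{LMT}]\label{thm:LMT}
Let $\Phi$ be the suspension flow of a closed oriented pseudo-Anosov mapping torus $M$. Let $S\subset M$ be a taut surface having non-negative intersection number with every closed orbit of $\Phi$. Then, after an isotopy, $S$ is almost transverse to $\Phi$.
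\end{theorem}

Here \emph{almost transverse} means positively transverse to a dynamic blowup $\Phi^\sharp$ of $\Phi$. All we need to know about the flow $\Phi^\sharp$ is that it is semiconjugate to $\Phi$: there is a map $\kappa\colon M\to M$, homotopic to the identity, which sends each forward orbit of $\Phi^\sharp$ onto a forward orbit of $\Phi$.

\begin{proposition}\label{prop:sheets}
Let $M$ be a closed oriented hyperbolic $3$-manifold and $k\geq3$. There are a finite cover $M_1$ and a closed oriented embedded $\pi_1$-injective surface $S\subset M_1$ such that
\begin{enumerate}
\item the preimage of $S$ in every finite cover of $M_1$ is taut;
\item the preimage of $S$ in $\HH^3$ contains planes $\Pi_1,\dots,\Pi_k$ whose closed positive sides $H_1,\dots,H_k$ are pairwise disjoint;
\item there is an infinite cyclic subgroup $C\leq\pi_1M_1$ such that, for all $j\neq l$, the stabilisers of $\Pi_j$ and $\Pi_l$ intersect exactly in $C$.
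\end{enumerate}
\end{proposition}

\begin{proof}
\step{Step 1: An embedded book.}
Apply Theorem~\ref{thm:sun} with $n=2k$. Map $\pi_1X_n$ to $\Z/n\Z$ by killing $\pi_1P$ and sending each quotient circle to a generator. The corresponding cover $Y$ consists of $2k$ copies of $P$ identified along their boundaries. We call the copies \emph{pages}, and the common boundary circles \emph{bindings}.

The complex $Y$ is aspherical, with second Betti number $2k-1>1$. So $B=\pi_1Y\leq\pi_1M$ is not virtually a surface group, and by Theorem~\ref{thm:virtual}(3) it is geometrically finite.

Let $Q$ be a compact core of $\HH^3/B$. It is homotopy equivalent to the book of $I$-bundles obtained by thickening $Y$. By Johannson's theorem \cite[Theorem 24.2]{Johannson}, such a homotopy equivalence can only rearrange the pages around the bindings (compare \cite{AC}). So $Q$ is itself a regular neighbourhood of an embedded copy of $Y$, with some cyclic order of the pages at each binding.

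By Theorem~\ref{thm:virtual}(2) and Scott's criterion for separability \cite{Scott}, there is a finite cover $M_1$ of $M$ such that $Q$ embeds in $M_1$ and $\pi_1M_1$ retracts onto $B$.

\step{Step 2: The surface.}
Choose one binding, and number the pages $P_1,\dots,P_{2k}$ in their cyclic order around it. Give the odd pages the orientation of $P$, and the even pages the opposite one. At the chosen binding, join $P_{2j-1}$ to $P_{2j}$ for each $j$, and push the resulting sheet off the binding into the wedge between these two pages.

At every other binding, match the odd pages with the even pages without crossings, and join them in the same way. Such a matching exists: repeatedly pair off and remove two neighbours of opposite parity. We obtain a closed oriented embedded surface $S\subset Q$.

Let $DP$ be the double of $P$. Map $Y$ to $DP$ by sending the odd pages to one half and the even pages to the other. The composite $S\to Y\to DP$ is an orientation-preserving covering. Since $\pi_1M_1$ retracts onto $B$ and $DP$ is aspherical, this composite extends, up to homotopy, to a map $M_1\to DP$. In particular $S$ is $\pi_1$-injective.

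Let $S'$ be the preimage of $S$ in a finite cover of $M_1$. Each component maps to $DP$ with positive degree, so no non-empty union of components is null-homologous. If $d$ is the total degree, then $|\chi(S')|=d\,|\chi(DP)|$. Any surface homologous to $S'$ also maps to $DP$ with total degree $d$. By Kneser's inequality, a component of degree $d'\neq0$ has $-\chi\geq|d'|\,|\chi(DP)|$. So $S'$ realises the Thurston norm, and (1) holds.

\step{Step 3: The planes.}
Fix a lift $\ell\subset\HH^3$ of the chosen binding, and let $\Pi_1,\dots,\Pi_k$ be the lifts of $S$ containing the $k$ sheets around $\ell$. They lie in a single component $\widetilde Q$ of the preimage of $Q$, and their stabilisers preserve $\widetilde Q$. The incidence graph of the lifted pages and bindings in $\widetilde Q$ is a tree. A lift of $S$ therefore cannot return to $\ell$ along a different sheet, so the $\Pi_j$ are distinct, and hence disjoint.

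The orientations of the pages alternate around $\ell$. After reversing the orientation of $S$ if necessary, $\ell$ therefore lies on the negative side of every $\Pi_j$. Each $\Pi_l$ is joined to $\ell$ by a short arc missing the other planes, so it lies on the negative side of each of them. This gives (2).

Let $C$ be the stabiliser of $\ell$, which is infinite cyclic. It preserves each adjacent lifted page, and so each $\Pi_j$. Conversely, the pages of $\Pi_j$ and their bindings form a subtree of the incidence tree. For $j\neq l$ these subtrees share no page, so they meet only in the vertex $\ell$. An element preserving both $\Pi_j$ and $\Pi_l$ therefore lies in $C$. This gives (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prongs}]
We may assume that $M$ is oriented. Take $M_1$, $S$, $\Pi_j$, $H_j$ and $C$ from Proposition~\ref{prop:sheets}.

\step{Step 1: The flow.}
Apply Theorem~\ref{thm:virtual}(4) to the class given by intersection number with $S$. We obtain a finite cover $M_2$ of $M_1$ which is a pseudo-Anosov mapping torus, and we use the notation $G,X,T,\varphi_0,\lambda$ of \S\ref{sec:pA} for it. Let $\gamma$ generate $C\cap G$.

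By Theorem~\ref{thm:LMT}, after an isotopy the preimage of $S$ in $M_2$ is positively transverse to a flow $\Phi^\sharp$ semiconjugate to the suspension flow $\Phi$. Move the $\Pi_j$ and $H_j$ by the lifted isotopy. A forward orbit of $\Phi^\sharp$ starting on $\Pi_j$ then remains in $H_j$. Lift the semiconjugacy to a $G$-equivariant map $\kappa\colon\HH^3\to\HH^3$, which moves points a bounded distance.

Identify the universal cover $\HH^3$ with $X\times\R$, so that $\Phi$ increases the second coordinate and $g(x,t)=(gx,t-\varphi_0(g))$. Write $\bar x$ for the image of $x\in X$ in $T$. We need two observations.
\begin{enumerate}
\item[(a)] If $\bar x=\bar y$, then forward orbits over $x$ and $y$ are at finite Hausdorff distance, because the flow shrinks vertical leaves.
\item[(b)] The function $((x,t),(y,t'))\mapsto\lambda^td_T(\bar x,\bar y)$ is continuous and $G$-invariant. As $M_2$ is compact, it is bounded on any set of pairs at bounded distance.
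\end{enumerate}

\step{Step 2: Almost disjoint subtrees.}
Let $A_j\subseteq T$ be the image of $\kappa(\Pi_j)$ under $(x,t)\mapsto\bar x$. It is connected, and invariant under the stabiliser of $\Pi_j$ in $G$. This stabiliser contains $\gamma$, and is the group of a closed surface of genus at least two. Point stabilisers in $T$ are cyclic, since $\ker\varphi_0$ acts freely. So $A_j$ is a $\gamma$-invariant subtree with more than one point.

We claim that for $j\neq l$, every point $\bar x\in A_j\cap A_l$ is fixed by $\gamma$. By Step~1 and (a), a forward orbit of $\Phi$ over $x$ stays within a bounded distance of both $H_j$ and $H_l$. These sets are disjoint, so the orbit stays within a bounded distance of both $\Pi_j$ and $\Pi_l$.

The group $G$ acts properly, and the stabiliser of each plane acts cocompactly on that plane. So the intersection of bounded neighbourhoods of the two planes lies within a bounded distance of an orbit of their common stabiliser $\langle\gamma\rangle$. Hence $\gamma$ moves the points $(x,t)$, $t\geq0$, a uniformly bounded distance. By (b), $\lambda^td_T(\bar x,\gamma\bar x)$ is bounded as $t\to\infty$. Thus $\gamma\bar x=\bar x$, as claimed.

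\step{Step 3: Counting directions.}
Suppose $\varphi_0(\gamma)=0$. Then $\gamma$ is an isometry of $T$ without fixed points, and its axis lies in every invariant subtree. This contradicts Step~2. So $\varphi_0(\gamma)\neq0$, and after replacing $\gamma$ by its inverse if necessary, $\gamma$ is a contraction. It has a unique fixed point $a$ in the metric completion $\overline T$.

Choose $y_j\in A_j\setminus\{a\}$. The subtree $A_j$ contains $[y_j,\gamma^my_j]$ for all $m$, and $\gamma^my_j\to a$. So $A_j$ contains $[y_j,a]\setminus\{a\}$. If $y_j$ and $y_l$ lay in the same direction at $a$ for some $j\neq l$, then $A_j\cap A_l$ would contain a non-degenerate arc, again contradicting Step~2.

There are therefore at least $k$ directions at $a$. A point of $\overline T\setminus T$ has only one direction, so $a\in T$. Since $k\geq3$, the point $a$ is the leaf of a singularity with at least $k$ prongs.
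\end{proof}

We can now prove the main result for cocompact lattices.

\begin{theorem}[Closed]\label{thm:closed}
Theorem~\ref{thm:main} holds when $\Gamma$ is cocompact.
\end{theorem}

\begin{proof}
By Selberg's lemma and Theorem~\ref{thm:prongs} with $k=5$, some finite index subgroup of $\Gamma$ satisfies the hypothesis of Proposition~\ref{prop:fibred}. Now apply Theorem~\ref{thm:criterion}.
\end{proof}

Theorems~\ref{thm:cusped} and~\ref{thm:closed} together give Theorem~\ref{thm:main}. Its last sentence follows on taking $E$ to be non-recursive.

\section{Consequences for equations, matrices and knots}\label{sec:further}

\begin{proof}[Proof of Corollary~\ref{cor:equations}]
Let $R$ be a finitely generated submonoid with undecidable membership problem. Item (1) is immediate. The solution language in (2) consists of the shortlex representatives of the elements of $R$. Shortlex representatives are computable in $G$, so this language is not recursive.
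\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:matrices}]
The group $\SL_2(\Z[\sqrt{-d}])$ is a lattice in $\SL_2(\mathbb C)$. A torsion-free subgroup of finite index maps isomorphically onto a lattice in $\Isom(\HH^3)$, to which Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knots}]
Suppose $M$ is neither Seifert fibred nor Sol. By geometrisation, either some piece of its torus decomposition is hyperbolic, or $M$ is a non-geometric graph manifold. In the first case the group of that piece embeds in $\pi_1M$, and Theorem~\ref{thm:main} applies. In the second case $\pi_1M$ contains $A(P_4)$ by \cite{NW}, and this group has a finitely generated submonoid with undecidable membership problem by \cite{LS}. This proves (1).

Sol manifolds are closed, so for (2) it remains to treat a Seifert fibred $M$ with non-empty boundary. Then $\pi_1M$ is virtually $F\times\Z$ with $F$ free. Rational subset membership is decidable in $F\times\Z$ by \cite{LS}, and decidability passes to finite extensions by a theorem of Grunschlag (see \cite{Lohrey}). Finally, the exterior of a knot is Seifert fibred exactly when the knot is trivial or a torus knot.
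\end{proof}

\end{document}
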